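\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtcolorbox{resultbox}{colback=gray!6,colframe=gray!40,boxrule=0.5pt}

\newcommand{\cost}{\operatorname{cost}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ratio}{\log^2\ell\,(\log\log\ell)^2}

\title{A Nearly Optimal Approximation Algorithm for\\ Multi-Criteria Survivable Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

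\begin{abstract}
In multi-criteria survivable network design (MC-SNDP), every edge of an undirected graph has $\ell$ nonnegative costs, and every pair of vertices has an edge-connectivity requirement. The task is to meet all requirements with a subgraph whose largest total cost is as small as possible. The best known approximation ratio is $\ell$, and the natural LP relaxation cannot certify a better one.

We give a deterministic polynomial-time $O(\ratio)$-approximation algorithm. The ratio depends neither on the size of the graph nor on the requirements. By a hardness result of Carlson, Makarychev, and Mosenzon for a single path, it is optimal up to a power of $\log\log\ell$. The algorithm covers any skew-supermodular requirement function given by a cut oracle, so the same ratio holds for element connectivity. Its main ingredient is a polynomial-size search in an exponentially large tree of partial paths, which also gives this ratio for robust shortest paths in directed graphs.
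\end{abstract}

\section{Introduction}

Many combinatorial decisions are made once and then judged in several ways. A communication network may be financed by several parties, each with its own price for every link. A route may have to be fixed before the traffic is known. A solution of small average cost can leave one party, or one scenario, with almost all of that cost. The \emph{multi-criteria}, or \emph{min-max}, model avoids this. Given a family $\mathcal S$ of feasible edge sets and nonnegative cost functions $c_1,\dots,c_\ell$, it asks for
\[
 \min_{F\in\mathcal S}\ \max_{i\in[\ell]}\ \sum_{e\in F}c_i(e).
\]
Minimizing the sum of the criteria loses a factor of $\ell$, and the challenge is to do much better. For spanning trees, $O(\log\ell/\log\log\ell)$ is achievable in polynomial time~\cite{CVZ10}. For $s$--$t$ paths in $n$-vertex graphs, $O(\log n\log\ell)$ is achievable in quasi-polynomial time~\cite{LXZ24}.

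Both problems are special cases of survivable network design, in which each pair $u,v$ must be joined by $r(u,v)$ edge-disjoint paths. So are Steiner tree, Steiner forest, and $k$-edge-connected spanning subgraph ($k$-ECSS). With one criterion, Jain's algorithm gives a $2$-approximation~\cite{Jain01}. With $\ell$ criteria, Laddha, Singh, and Vempala~\cite{LSV22} obtained ratio $\ell$ and showed that this is the integrality gap of the natural LP. Recently, Taziki and Vakilian~\cite{TV26} asked whether the structure of connectivity problems allows a logarithmic dependence on $\ell$. They obtained $O(\log\ell)$ for connectivity augmentation and $O(\log k\log\ell)$ for $k$-ECSS. Their method uses the cactus of global minimum cuts, and so needs all pairs to have the same requirement. This leaves the general problem.

\begin{quote}
\emph{Does multi-criteria survivable network design, with arbitrary requirements, have a polynomial-time approximation that is polylogarithmic in the number of criteria?}
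\end{quote}

We show that it does, with the best possible exponent of $\log\ell$.

\subsection{Our Results}

In \emph{multi-criteria survivable network design} (MC-SNDP), the input is an undirected multigraph $G=(V,E)$, integer requirements $r(u,v)\ge0$, and cost functions $c_1,\dots,c_\ell$. We seek a set $F\subseteq E$ containing $r(u,v)$ edge-disjoint $u$--$v$ paths for all $u,v$ that minimizes $\cost(F):=\max_i c_i(F)$.

\begin{resultbox}
\textbf{Result 1 (Survivable network design; Theorem~\ref{thm:main}).}
MC-SNDP has a deterministic polynomial-time $O(\ratio)$-approximation algorithm.
\end{resultbox}

We know of no earlier polylogarithmic guarantee for general requirements, even in quasi-polynomial time. The lower bound of~\cite{CMM26} excludes ratio $o(\log^2\ell/(\log\log\ell)^4)$ already for one pair with requirement one, unless NP has subexponential-time algorithms (Theorem~\ref{thm:hard}). Thus the approximability of MC-SNDP is $\widetilde\Theta(\log^2\ell)$. We do not close the remaining gap of $(\log\log\ell)^6$. For $k$-ECSS with small $k$, the ratio of~\cite{TV26} is better than ours.

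Our proof applies to general skew-supermodular requirement functions, which lets us handle vertex failures as well.

\begin{resultbox}
\textbf{Result 2 (Element and vertex connectivity; Theorem~\ref{thm:vertex}).}
Result~1 also holds for element-connectivity requirements. For vertex-connectivity requirements of at most $k$, it holds with a randomized algorithm and an additional factor of $O(k^3\log n)$.
\end{resultbox}

The algorithm repeatedly finds paths in auxiliary directed graphs. On its own, this subroutine gives the following.

\begin{resultbox}
\textbf{Result 3 (Directed paths; Corollary~\ref{cor:path}).}
The multi-criteria $s$--$t$ path problem in directed graphs has a deterministic polynomial-time $O(\ratio)$-approximation algorithm.
\end{resultbox}

\subsection{Related Work}

\paragraph{Multi-criteria combinatorial optimization.}
For paths, Kasperski and Zieli\'nski~\cite{KZ18} gave ratio $\widetilde O(\sqrt n)$ in polynomial time. Li, Xu, and Zhang~\cite{LXZ24} gave $O(\log n\log\ell)$ in quasi-polynomial time. Bamas, Li, and Rohwedder~\cite{BLR25} developed a framework for dynamic programs with packing constraints, which yields ratio $n^\varepsilon$ in time $n^{O(1/\varepsilon)}$. Makarychev, Ovsiankin, and Tani~\cite{MOT24} gave quasi-polynomial-time polylogarithmic approximations for paths and group Steiner trees under $\ell_p$ objectives. The nearly log-squared hardness for paths is due to Carlson, Makarychev, and Mosenzon~\cite{CMM26}.

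\paragraph{Survivable network design.}
We use several standard tools. Covering the most deficient cuts phase by phase goes back to~\cite{WGMV95,GGPSTW94}. Covering the cuts around one minimal deficient set by a directed path is close to Nutov's approach to node-weighted problems~\cite{Nutov10}. Our LP rounding builds on Jain's uncrossing and counting arguments~\cite{Jain01} and on their use with side constraints in~\cite{LSV22}. The idea of completing a partial solution under the summed cost, once this has become cheap, appears in~\cite{TV26}. Exponential weights on the criteria are classical~\cite{PST95}.

\paragraph{Recursive search and region growing.}
Our path algorithm recurses on segments of a path and passes on the effect of earlier segments, as in the recursive greedy algorithm of Chekuri and P\'al~\cite{CP05}. We keep the recursion polynomial by region growing with doubly exponential thresholds, an idea of Seymour~\cite{Seymour95}. The closest antecedent is the multi-embedding of Bartal and Mendel~\cite{BM04}, which represents every path of a metric in a tree of polynomial size. There the metric is given in advance. Here the available moves are directed and depend on the whole history of the path. Recursive calls with size budgets also appear in Parys's algorithm for parity games~\cite{Parys19}.

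\section{Our Techniques}

Scale the costs so that an optimal solution $O$ costs at most $1$. We keep a weight $w_i\ge1$ for each criterion, and call $\langle w,c(e)\rangle=\sum_iw_ic_i(e)$ the \emph{price} of an edge $e$. Buying a path $R$ multiplies $w_i$ by at least $2^{\lambda c_i(R)}$, where $1/\lambda=O(\log\ell\,(\log\log\ell)^2)$. If $\|w\|_1$ stays polynomial in $\ell$, then all paths together cost $O(\log\ell/\lambda)$ under every criterion. So we must make progress while increasing $\|w\|_1$ slowly.

\paragraph{Reducing augmentation to a path problem (Section~\ref{sec:reduction}).}
Suppose the most deficient cuts of the current subgraph lack $p$ edges, and $\nu$ of them are inclusion-minimal. We build a directed graph in which every $s$--$t$ path decreases $p$ or $\nu$. By a moat-packing argument, one such path uses only edges of $O$ and has price $O(\|w\|_1/(p\nu))$. If we can compete with this path, the growth of $\log\|w\|_1$ is governed by the double harmonic sum $\sum_{p,\nu}1/(p\nu)$.

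\paragraph{Removing the dependence on the graph and the requirements (Section~\ref{sec:rounding}).}
That sum may be as large as $\log r_{\max}\log n$, where $r_{\max}$ is the largest requirement. We reduce it to $O(\log^2\ell)$ using the natural LP, in spite of its integrality gap. Iterative rounding with threshold $1/4$ loses only a constant factor for as long as it can proceed. When it stops, the tight cuts have requirement $O(\ell)$ and their laminar family has $O(\ell)$ leaves. From this we get $p=O(\ell^2)$ and $\nu=O(\ell)$.

\paragraph{Finding the path (Section~\ref{sec:path}).}
A path of minimum price is not good enough, since it may put a huge cost on one light criterion. We instead build walks from $L=\operatorname{poly}(\ell)$ steps of price at most $1$, updating the weights after each step. These walks form an exponentially large tree. Suppose two walks reach the same vertex after the same number of steps, and they diverged $d$ steps ago. Then their weights differ by $O(\lambda d)$ in $\ell_1$-norm. The rest of the unknown good path costs at most $1$ in every criterion, so its price differs by $O(\lambda d)$ between the two walks. We may therefore discard one walk in favor of the other, at a loss proportional to $d$.

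Keeping one walk per vertex and depth can accumulate a total $d$ of order $L^2$. We show how to keep polynomially many walks so that the total is $O(L\log L\,(\log\log L)^2)$. Within a block of depths, we explore from each starting walk under a sequence of increasing size budgets. An exploration that needs a larger budget earns a higher rank, and it stops when it meets an earlier exploration of still higher rank. Few explorations can have high rank, which bounds the running time. The good path is only ever redirected to a higher rank, which bounds the loss.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are to base $2$. Costs are nonnegative rationals, and we assume $\ell\ge4$ by adding zero criteria. We write $c(e)=(c_1(e),\dots,c_\ell(e))$ and $\bar c(e)=\sum_ic_i(e)$. These extend additively to edge sets and paths, and linearly to vectors $x$ indexed by edges. For $A\subseteq E$ and $S\subseteq V$, the set $\delta_A(S)$ consists of the edges of $A$ with exactly one endpoint in $S$. We write $x(\delta(S))$ for the total $x$-value of the edges crossing $S$, and $\one_A$ for the incidence vector of $A$.

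\subsection{Network Design Problems}

\paragraph{Skew-supermodular functions.}
A function $f:2^V\to\mathbb Z$ with $f(\emptyset)=f(V)=0$ is \emph{skew-supermodular} if, for all $S,T\subseteq V$,
\[
 f(S)+f(T)\le\max\{f(S\cap T)+f(S\cup T),\ f(S\setminus T)+f(T\setminus S)\}.
\]
A set $F\subseteq E$ \emph{covers} $f$ if $|\delta_F(S)|\ge f(S)$ for all $S$. Subtracting the cut function of a graph or hypergraph preserves skew-supermodularity, because cut functions are symmetric and submodular. In particular, the residual function $f_H(S):=f(S)-|\delta_H(S)|$ is skew-supermodular for every $H\subseteq E$. Subtracting an integer $q\ge0$ on all sets other than $\emptyset$ and $V$ also preserves the property. Indeed, the inequality is trivial if $S$ or $T$ is $\emptyset$ or $V$. Otherwise its left side falls by $2q$ and its right side by at most $2q$.

A \emph{cut oracle} for $f$ takes $x\in\mathbb Q^E_{\ge0}$ and disjoint $X,Y\subseteq V$. It returns a set $S$ with $X\subseteq S\subseteq V\setminus Y$ that minimizes $x(\delta(S))-f(S)$, together with this minimum.

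MC-SNDP asks for a cover of $f(S)=\max\{r(u,v):u\in S,\ v\notin S\}$, which is skew-supermodular~\cite{Jain01}. Its cut oracle computes, for each ordered pair $(u,v)$, a minimum cut separating $X\cup\{u\}$ from $Y\cup\{v\}$. It returns the best of these, or $\emptyset$ or $V$ if one of them is allowed and better. From now on, $f$ is any skew-supermodular function with a polynomial-time cut oracle, and $E$ covers $f$.

\begin{theorem}[Jain~\cite{Jain01}]\label{thm:jain}
Let $g$ be skew-supermodular, and let $x\in[0,1]^{E'}$ satisfy $x(\delta(S))\ge g(S)$ for all $S$.
\begin{enumerate}
\item Given a nonnegative cost function $\bar c$ and a separation oracle for these constraints, one can find in polynomial time a set $A\subseteq E'$ that covers $g$ and has $\bar c(A)\le2\bar c(x)$.
\item Suppose $0<x_e<1$ for all $e\in E'$, and call $S$ \emph{tight} if $x(\delta(S))=g(S)$. The vectors $\one_{\delta_{E'}(S)}$ of any maximal laminar family of tight sets span those of all tight sets.
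\end{enumerate}
\end{theorem}

\paragraph{Deficiency and cores.}
The \emph{deficiency} of $H\subseteq E$ is $p=\max_Sf_H(S)$. It is zero exactly when $H$ covers $f$. If $p\ge1$, let $\F=\{S:f_H(S)=p\}$. The inclusion-minimal members of $\F$ are the \emph{cores} of $H$.

\begin{observation}\label{obs:cores}
If $S,T\in\F$, then $S\cap T,S\cup T\in\F$ or $S\setminus T,T\setminus S\in\F$. Every core is contained in or disjoint from every member of $\F$. In particular, the cores are pairwise disjoint.
\end{observation}

\begin{proof}
The first statement follows from skew-supermodularity and the maximality of $p$. If $S$ is a core, minimality gives $S\cap T=S$ in the first case and $S\setminus T=S$ in the second.
\end{proof}

\paragraph{Normalized instances.}
An instance is \emph{normalized} if $c_i(e)\le1$ for all $i$ and $e$, and some cover $O$ of $f$ has $\cost(O)\le1$. In Sections~\ref{sec:reduction} and~\ref{sec:rounding} the instance is normalized, and $O$ is such a cover. It is used only in the analysis. Note that for all $H$ and $S$,
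\begin{equation}\label{eq:O}
 |\delta_{O\setminus H}(S)|\ge f_H(S).
\end{equation}

\section{Reducing Augmentation to a Path Problem}\label{sec:reduction}

\begin{theorem}\label{thm:reduction}
Let $H\subseteq E$ have deficiency $p\ge1$ and $\nu$ cores. In polynomial time we can construct a directed graph $D$ with vertices $s,t$. Each arc either is \emph{free}, with all costs zero, or is an orientation of an edge of $E\setminus H$ and has the costs of that edge. Moreover:
\begin{enumerate}
\item If $A$ is the set of edges used by an $s$--$t$ path, then $H\cup A$ has deficiency less than $p$ or has fewer than $\nu$ cores.
\item For every $w\in\mathbb R^\ell_{\ge0}$, some $s$--$t$ path $R^*$ has $\cost(R^*)\le1$ and $\langle w,c(R^*)\rangle\le4\|w\|_1/(p\nu)$.
\end{enumerate}
\end{theorem}

For a core $C$, let $\F_C$ consist of the members of $\F$ that contain no core other than $C$. By Observation~\ref{obs:cores}, these are the members that contain $C$ and are disjoint from all other cores.

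\begin{claim}\label{clm:ring}
The family $\F_C$ is closed under intersection and union. If $S\in\F_C$ and $T\in\F_{C'}$ with $C'\ne C$, then $S\setminus T\in\F_C$.
\end{claim}

\begin{proof}
If $S,T\in\F_C$, then $S\setminus T$ contains no core, so it is not in $\F$. Hence $S\cap T,S\cup T\in\F$, and both contain no core other than $C$. If $T\in\F_{C'}$ instead, then $S\cap T$ contains no core. Hence $S\setminus T\in\F$, and it contains no core other than $C$.
\end{proof}

\paragraph{Constructing the graph.}
For each core $C$, fix a vertex $s_C\in C$ and define a directed graph $D_C$ on $V\cup\{t\}$ with the following arcs:
\begin{itemize}
\item both orientations of every edge of $E\setminus H$;
\item a free arc $uv$ whenever every member of $\F_C$ containing $u$ also contains $v$;
\item a free arc $ut$ whenever no member of $\F_C$ contains $u$.
\end{itemize}
The graph $D$ consists of copies of the graphs $D_C$ that share only $t$, and a new vertex $s$ with a free arc to each $s_C$. For $A\subseteq E\setminus H$, let $D_C[A]$ consist of the free arcs of $D_C$ and the orientations of the edges of $A$.

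\begin{claim}\label{clm:reach}
A set $S\subseteq V$ is in $\F_C$ if and only if $s_C\in S$ and no free arc of $D_C$ leaves $S$. Consequently, $t$ is unreachable from $s_C$ in $D_C[A]$ if and only if some $S\in\F_C$ has $\delta_A(S)=\emptyset$. In that case, the vertices reachable from $s_C$ form the smallest such set.
\end{claim}

\begin{proof}
Members of $\F_C$ satisfy the condition by construction. Conversely, let $S$ satisfy it and let $u\in S$. There is no arc $ut$, so $u$ lies in some member. The intersection $M_u$ of all members containing $u$ is a member by Claim~\ref{clm:ring}. There is a free arc from $u$ to every other vertex of $M_u$, so $M_u\subseteq S$. Thus $S=\bigcup_{u\in S}M_u\in\F_C$.

It follows that the members with $\delta_A(S)=\emptyset$ are exactly the subsets of $V$ that contain $s_C$ and that no arc of $D_C[A]$ leaves. This gives the remaining statements.
\end{proof}

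\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\emph{First property.} After its first arc, an $s$--$t$ path lies in a single graph $D_C$. By Claim~\ref{clm:reach}, its edge set $A$ crosses every member of $\F_C$. Suppose $H\cup A$ still has deficiency $p$. Each of its cores belongs to $\F\setminus\F_C$, and so contains a core of $H$ other than $C$. The new cores are disjoint, so there are at most $\nu-1$ of them.

\emph{Second property.} Give each edge the price $\pi(e)=\langle w,c(e)\rangle$. Let $d_C(u)$ be the minimum price of a path from $s_C$ to $u$ in $D_C[O\setminus H]$, and let $\Delta=\min_Cd_C(t)$. By~\eqref{eq:O} and Claim~\ref{clm:reach}, $\Delta$ is finite. A simple path attaining $\Delta$ uses each edge of $O$ at most once, so its cost is at most $1$. It remains to bound $\Delta$.

We first show that no vertex $u$ has $d_C(u)<\Delta/2$ and $d_{C'}(u)<\Delta/2$ for distinct cores $C,C'$. Otherwise, let $A$ be the set of edges on the two paths to $u$. Since $\pi(A)<\Delta$, the vertex $t$ is unreachable in both $D_C[A]$ and $D_{C'}[A]$. The reachable sets $S\in\F_C$ and $T\in\F_{C'}$ both contain $u$, and no edge of $A$ crosses either. Then no edge of $A$ crosses $S\setminus T$, which belongs to $\F_C$ by Claim~\ref{clm:ring} and misses $u$. This contradicts the minimality of $S$ in Claim~\ref{clm:reach}.

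For $0\le y<\Delta/2$, the ball $S_C(y)=\{u\in V:d_C(u)\le y\}$ belongs to $\F_C$ by Claim~\ref{clm:reach}. By~\eqref{eq:O}, at least $p$ edges of $O\setminus H$ cross it. Now fix an edge $e=uv$ of $O\setminus H$. The endpoint $u$ lies in balls of at most one core $C$. Such a ball contains $u$ but not $v$ only if $d_C(u)\le y<d_C(u)+\pi(e)$. Counting both endpoints of every edge gives
\[
 \nu p\,\frac\Delta2\ \le\ \sum_C\int_0^{\Delta/2}|\delta_{O\setminus H}(S_C(y))|\,dy\ \le\ 2\pi(O)\ \le\ 2\|w\|_1 .
\]

\emph{Running time.} With $x=\one_H$, the cut oracle finds $p$. It also finds a member of $\F$ that contains $X$ and avoids $Y$, if there is one. To list the cores, we repeatedly find a member avoiding the cores found so far, and shrink it to a minimal member by trying to exclude each of its vertices. After that, each possible free arc is decided by at most one query.
\end{proof}

\section{Rounding a Fractional MC-SNDP Solution}\label{sec:rounding}

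In this section we bound the deficiency and the number of cores in terms of $\ell$ alone.

\begin{theorem}\label{thm:rounding}
In a normalized instance, both of the following can be done in polynomial time.
\begin{enumerate}
\item Find a set $H\subseteq E$ with $\cost(H)\le12$ and deficiency at most $6\ell^2$.
\item Given $H$ of deficiency $p\ge1$, find a set $A$ with $\cost(A)\le8/p$ such that $H\cup A$ has deficiency less than $p$ or has at most $2\ell$ cores.
\end{enumerate}
\end{theorem}

\paragraph{Description of the algorithm.}
Both parts use a procedure $\textsc{Round}(H,q)$, where $q\ge0$ is an integer. It maintains a set $A\subseteq E\setminus H$, initially empty, and the following LP in variables $Z$ and $x_e$ for $e\in E\setminus(H\cup A)$:
\[
\boxed{
\begin{aligned}
\min\quad & Z+\bar c(x)/\ell\\
\text{s.t.}\quad & x(\delta(S))\ge f_{H\cup A}(S)-q &&\forall\,\emptyset\ne S\subsetneq V,\\
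& c_i(x)+c_i(A)/4\le Z &&\forall i\in[\ell],\\
& 0\le x\le1.
\end{aligned}}
\]
The cut oracle separates the constraints, so we can compute an optimal vertex $(x,Z)$ in polynomial time~\cite{GLS88}. If some $x_e\ge1/4$, we add $e$ to $A$ and repeat. Otherwise we stop.

\begin{claim}\label{clm:cost}
If the initial cut constraints and bounds are satisfied by a vector $x$ with $c_i(x)\le b$ for all $i$, then the procedure stops with $\cost(A)\le8b$.
\end{claim}

\begin{proof}
The first LP has value at most $2b$. When $e$ is added to $A$, deleting the coordinate $x_e$ leaves a feasible solution with the same $Z$, because $1/4\le x_e\le1$. So the value never increases, and at the end $c_i(A)/4\le Z\le2b$.
\end{proof}

Consider the final set $A$ and the final vertex $(x,Z)$. Let $g=f_{H\cup A}-q$, with $g(\emptyset)=g(V)=0$. Call $S$ tight if $x(\delta(S))=g(S)$.

\begin{claim}\label{clm:structure}
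Every tight set has $g(S)\le6\ell$. If $H\cup A$ has deficiency $q+1$, then it has at most $2\ell$ cores.
\end{claim}

\begin{proof}
Let $E^+$ be the support of $x$, so $0<x_e<1/4$ on $E^+$. All cuts and degrees in this proof are taken in $E^+$. Take a maximal laminar family of tight sets, and a subfamily $\B$ whose cut vectors form a basis of its span. We may require $\B$ to contain any one prescribed tight set $S_0$ with $g(S_0)\ge1$, since its cut vector is nonzero. By Theorem~\ref{thm:jain}, $\B$ spans all tight cut constraints. Since $(x,Z)$ is a vertex and there are $\ell$ cost constraints,
\begin{equation}\label{eq:rank}
 |E^+|\le|\B|+\ell .
\end{equation}
Every $S\in\B$ has a nonempty cut, so $g(S)=x(\delta(S))$ is a positive integer.

Assign each vertex to the smallest set in $\B\cup\{V\}$ that contains it. Let $n(S)$ be the total degree of the vertices assigned to $S$. Define $\sigma(S)=\max\{n(S)-2,0\}$, and let $\sigma$ be the sum of $\sigma(S)$ over $\B\cup\{V\}$. View $\B$ as a forest under inclusion, with $n_0$ leaves.

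A leaf $S$ has $n(S)\ge5$, because $x(\delta(S))\ge1$ and all values are below $1/4$. Hence $\sigma\ge3n_0$. A set $S$ with exactly one child $T$ has $n(S)\ge2$. Indeed, every edge in exactly one of $\delta(S)$ and $\delta(T)$ has an endpoint assigned to $S$. There is such an edge, by linear independence. It cannot be the only one, since its value would then be the integer $|g(S)-g(T)|$. Finally, at most $n_0$ sets of $\B$ have two or more children. Therefore
\[
 2|E^+|=\sum_{S\in\B\cup\{V\}}n(S)\ \ge\ \sigma+2(|\B|-n_0)\ \ge\ 2|\B|+\sigma/3 .
\]
With~\eqref{eq:rank}, this gives $\sigma\le6\ell$.

Let $S\in\B$ have children $T_1,T_2,\dots$. Every edge crossing $S$ crosses a child or has an endpoint assigned to $S$. So the integer $g(S)-\sum_jg(T_j)$ is at most $\lfloor n(S)/4\rfloor\le\sigma(S)$. Summing over $S_0$ and its descendants gives $g(S_0)\le\sigma\le6\ell$.

Now suppose $H\cup A$ has deficiency $q+1$. Then $\max g=1$, so every set in $\B$ is a most deficient set. By Observation~\ref{obs:cores}, all vertices of a core are assigned to the same set. The cores are disjoint, and each is crossed by at least $5$ edges of $E^+$. A set that receives $a\ge1$ cores thus has $\sigma(S)\ge5a-2\ge3a$. Hence there are at most $\sigma/3\le2\ell$ cores.
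\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
For the second part, run $\textsc{Round}(H,p-1)$. Only sets with $f_H(S)=p$ have a positive requirement, and that requirement is $1$. By~\eqref{eq:O}, the vector $\one_{O\setminus H}/p$ is feasible. The statement follows from Claims~\ref{clm:cost} and~\ref{clm:structure}.

For the first part, run $\textsc{Round}(\emptyset,6\ell^2)$. The vector $\one_O$ is feasible initially, so $\cost(A)\le8$. We show that the final fractional solution is cheap even under $\bar c$. Let $y=\one_{O\setminus A}/\ell$, so that $c_i(y)\le1/\ell$ and $\bar c(y)\le1$. If $S$ is tight and $g(S)\ge1$, then $f_A(S)>6\ell^2$. By~\eqref{eq:O} and Claim~\ref{clm:structure},
\[
 y(\delta(S))>6\ell\ge g(S).
\]
Thus $(y,Z+1/\ell)$ satisfies every constraint of the final LP, except possibly cut constraints that are slack at $(x,Z)$. A small step from $(x,Z)$ towards this point is therefore feasible. By optimality,
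\[
 Z+\bar c(x)/\ell\ \le\ Z+1/\ell+\bar c(y)/\ell ,
\]
so $\bar c(x)\le2$. Theorem~\ref{thm:jain} now gives a set $A'\subseteq E\setminus A$ that covers $g$ and has $\bar c(A')\le4$. The set $A\cup A'$ has cost at most $12$ and deficiency at most $6\ell^2$.
\end{proof}

\section{Finding a Path under Many Criteria}\label{sec:path}

For an integer $K\ge3$, define
\begin{equation}\label{eq:param}
 \rho=\lceil\log K\rceil,\qquad m=4\rho+5,\qquad \lambda=\frac1{8Km^2}.
\end{equation}

\begin{theorem}\label{thm:path}
Let $D$ be a directed graph with distinct vertices $s,t$ and arc costs in $[0,1]^\ell$. Let $w$ be a rational vector with all $w_i\ge1$ and $\|w\|_1\le2^K$. Suppose $D$ has an $s$--$t$ path $R^*$ with $\cost(R^*)\le1$. Without knowing $R^*$, and in time polynomial in the input size and $2^K$, we can find an $s$--$t$ path $R$ and a vector $w'$ such that
\[
 w_i'\ge w_i\,2^{\lambda c_i(R)}\quad\text{for all }i\in[\ell],
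 \qquad
 \|w'\|_1\le\|w\|_1+\frac{\langle w,c(R^*)\rangle+1}{K}.
\]
\end{theorem}

We first prove a statement about trees that does not mention costs.

\subsection{Searching a Labelled Tree}

A \emph{labelled tree} is a rooted tree whose leaves all have depth $L$, in which each node $P$ has one of $N$ labels, $\lab(P)$. Nodes with equal labels have equal depth, and siblings have distinct labels. We write $|P|$ for the depth of $P$, and count every node as its own descendant. If $\lab(P)=\lab(Q)$, then $d(P,Q)$ denotes the number of edges from either node to their lowest common ancestor. The tree is accessed through an oracle that lists the children of a node and their labels.

\begin{definition}
A function $\psi$ from the nodes to $[-\infty,+\infty]$ is a \emph{potential} if
\begin{itemize}
\item[(P1)] every non-leaf $P$ has a child $Q$ with $\psi(Q)\le\psi(P)$, and
\item[(P2)] $\psi(Q)\le\psi(P)+d(P,Q)$ whenever $\lab(P)=\lab(Q)$.
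\end{itemize}
\end{definition}

\begin{theorem}\label{thm:search}
Let $L=m^h$ with $1\le h\le K$. A deterministic algorithm, using $\operatorname{poly}(N,L)$ steps and oracle calls, outputs a set of leaves with the following property. For every potential $\psi$, some output leaf $Q$ has $\psi(Q)\le\psi(\mathrm{root})+hm^2L$.
\end{theorem}

\paragraph{Description of the algorithm.}
A \emph{block of level $j$} is an interval of depths $[a,b]$ with $b=a+m^j$ and $a$ a multiple of $m^j$. For $j\ge1$, it splits into $m$ sub-blocks of level $j-1$, with consecutive ones sharing an endpoint. The procedure $\textsc{Search}(I,S,\Gamma,z)$ receives:
\begin{itemize}
\item a block $I=[a,b]$ of some level $j$;
\item a set $S$ of \emph{sources} with distinct labels and depths in $I$, all descending from one node of depth $a$;
\item a set $\Gamma$ of \emph{blocked} labels, disjoint from $\lab(S)$;
\item an integer $z\ge0$, which defines the \emph{budget} $2^z$.
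\end{itemize}
It builds a set $U$ of nodes. To \emph{offer} a node means to add it to $U$ unless its label is already in $\lab(U)$. Put
\[
 z_r=z-\lfloor z/2^r\rfloor\quad(0\le r\le\rho),\qquad z_{\rho+1}=z .
\]
The procedure runs as follows.
\begin{enumerate}
\item Set $U=S$. If $|U|>2^z$, now or after any later offer, return $U$ at once.
\item If $j=0$, offer every child with an unblocked label of the source of depth $a$, if there is such a source. Return $U$.
\item If $j\ge1$, run one \emph{stage} for each sub-block $I'=[a',b']$, in order of depth, and then return $U$. During a stage, labels may carry a \emph{mark} in $\{0,\dots,\rho\}$. Marks are local to the stage, and initially there are none. At the start of the stage, list the nodes $P\in U$ with $a'\le|P|<b'$. Go through this list, skipping any node whose label has become marked. For each other node $P$, set $X=\{P\}$ and do the following for $r=0,1,\dots,\rho$.
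\begin{enumerate}
\item Replace $X$ by $\textsc{Search}\bigl(I',\,X,\,\Gamma\cup\{\text{labels with mark}>r\},\,z_{r+1}\bigr)$, and offer all nodes of $X$. We say that this sub-call has \emph{rank} $r$.
\item If $|X|\le2^{z_{r+1}}$, give mark $r$ to all labels in $\lab(X)$ and go on to the next node of the list.
\end{enumerate}
\end{enumerate}

By induction on $j$, the output contains $S$ and consists of descendants of sources, with distinct unblocked labels and depths in $I$. Each sub-call receives a valid input, because $\lab(P)$ is unblocked and unmarked, and the blocked set shrinks as $r$ grows. We record three further facts.
\begin{itemize}
\item While a node $P$ is being handled, the set $X$ only grows.
\item Unless the call returns early, the handling of $P$ ends with marking in step~3(b). Indeed, for $r=\rho$ we have $|X|\le|U|\le2^z$.
\item Marks never decrease within a stage, since a sub-call of rank $r$ returns no label with mark above $r$.
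\end{itemize}

The algorithm calls $\textsc{Search}([0,L],\{\mathrm{root}\},\emptyset,\lceil\log N\rceil)$ and outputs the leaves in the returned set.

\paragraph{Bounding the running time.}

\begin{claim}\label{clm:time}
The algorithm makes at most $8N^3L^2$ calls to \textsc{Search}.
\end{claim}

\begin{proof}
We first show that a stage makes at most $2^{z-z_r}$ sub-calls of rank $r$. For $r=0$ this holds because $z_0=0$ and the list has at most $2^z$ nodes.

Let $r\ge1$. The source set of a rank-$r$ sub-call is the output of a rank-$(r-1)$ sub-call that exceeded its budget. So it has more than $2^{z_r}$ labels, and none of them has a mark of $r$ or more. All of them receive a mark of at least $r$ before the next node of the list is handled. Hence the source sets of the rank-$r$ sub-calls in one stage have pairwise disjoint label sets. When the last of these sub-calls is made, all those labels lie in $\lab(U)$ and $|U|\le2^z$. This proves the bound.

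Let $\beta=(2N)^{1/h}$. All budgets are at most $2N$, and $2^\rho\ge h$, so $2^{z-z_\rho}\le\beta$. For $r<\rho$ we have $z-z_r\le2(z-z_{r+1})+1$. Therefore
\[
 \sum_{r=0}^{\rho}2^{z-z_r}\,4^{z_{r+1}}\le(2\rho+\beta)\,4^z .
\]
By induction on $j$, a call of level $j$ with budget $2^z$ leads to at most $4^z(m^2\beta)^j$ calls, including itself. This is clear for $j=0$, and for $j\ge1$ the number is at most
\[
 1+m(2\rho+\beta)\,4^z(m^2\beta)^{j-1}\le4^z(m^2\beta)^j .
\]
For the initial call, the bound is at most $(2N)^2\cdot L^2\cdot2N$.
\end{proof}

\paragraph{Bounding the loss in potential.}
A call is \emph{complete} if its output $U$ has $|U|\le2^z$. A complete call does not return early. An \emph{exit} of a complete call is a descendant of a source, with depth in $I$, that either has a blocked label, or lies in $U$ and has depth $b$.

\begin{claim}\label{clm:loss}
Let $\psi$ be a potential, and let $U$ be the output of a complete call of level $j$. For every $P\in U$ there is an exit $Q$ with $|Q|\ge|P|$ and
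\[
 \psi(Q)\le\psi(P)+\frac{jm^2}{2}\,(|Q|-|P|)+m^{j+1}.
\]
\end{claim}

\begin{proof}
All descendants of sources have a common ancestor of depth $a$. So by (P2), we may \emph{jump} between two such nodes that have the same label, with depth in $I$, and increase $\psi$ by at most $m^j$.

We use induction on $j$. If $|P|=b$, take $Q=P$. So assume $|P|<b$. If $j=0$, then $P$ is the source of depth $a$. Move to the child given by (P1). If its label is blocked, it is an exit. Otherwise we jump to the node of $U$ with that label, which is an exit.

Let $j\ge1$. We first check that every label of $U$ with depth in $[a',b')$ is marked at the end of the stage for $[a',b']$. Later stages add no nodes of such depth. A node present at the start of the stage is on the list, so it is either skipped as marked or is marked when handled. A node added during the stage lies in a set $X$, whose labels are all marked when the handling ends.

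Starting at $P$, we now construct a sequence of nodes of nondecreasing depth. Consider the stage with $a'\le|P|<b'$. The current label has a final mark $r$ in this stage, which was assigned after a complete sub-call of rank $r$. In one \emph{round}, we jump to the node with the current label in the output of that sub-call, and then move to the exit of the sub-call given by induction. There are three cases.
\begin{enumerate}
\item The new label is in $\Gamma$. We have reached an exit of the present call, and we stop.
\item The new label had a mark above $r$ when the sub-call was made. Its final mark is also above $r$, and we perform another round in the same stage.
\item The new node is in the output of the sub-call and has depth $b'$. Its label is then in $\lab(U)$. If $b'<b$, that label is marked at the end of the next stage, and we continue there. If $b'=b$, we jump to the node of $U$ with this label, which is an exit, and stop.
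\end{enumerate}

Let $Q$ be the last node and $\Delta=|Q|-|P|$. Each stage has at most $\rho+1$ rounds, and at most $2+\Delta/m^{j-1}$ stages are visited. A round increases $\psi$ by at most $(j-1)m^2/2$ per unit of depth gained, plus $m^j$ for the jump and $m^j$ from the induction. Including the possible final jump, the total increase is at most
\[
 \frac{(j-1)m^2}{2}\Delta+2m^j(\rho+1)\Bigl(2+\frac{\Delta}{m^{j-1}}\Bigr)+m^j
 =\Bigl(\frac{(j-1)m^2}{2}+2(\rho+1)m\Bigr)\Delta+(4\rho+5)m^j .
\]
Since $m=4\rho+5$, this is at most $jm^2\Delta/2+m^{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Each call does polynomial work outside its sub-calls, so Claim~\ref{clm:time} bounds the running time. The initial call is complete, since its budget is at least $N$. It has no blocked labels, so its exits are output leaves. Applying Claim~\ref{clm:loss} to the root gives a leaf whose potential is at most $\psi(\mathrm{root})+hm^2L/2+mL\le\psi(\mathrm{root})+hm^2L$.
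\end{proof}

\subsection{From Tree Search to Paths}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Subdivide every arc into $2^{K+2}$ arcs that share its cost equally. We regard $R^*$ as a simple path in the subdivided graph.

\paragraph{Constructing the tree.}
Let $L=m^h\le8m2^K$ with $h\ge1$. Since $m\ge8$ and $K\ge3$, we have $h\le K/3+2\le K$. Each node $P$ of our tree has a vertex $v(P)$, a weight vector $w(P)$, and the label $(v(P),|P|)$. The root has vertex $s$ and weights $w$.

Let $|P|<L$, and give each arc $e$ the price $\langle w(P),c(e)\rangle$. For every vertex $v'$ that can be reached from $v(P)$ at price at most $1$, fix a cheapest path $\tau$ to it. Create a child $Q$ with
\[
 v(Q)=v',\qquad w_i(Q)=w_i(P)\bigl(1+\lambda c_i(\tau)\bigr).
\]
This includes $v'=v(P)$, with the empty path. Weights never decrease, and
\begin{equation}\label{eq:step}
 \|w(Q)-w(P)\|_1=\lambda\langle w(P),c(\tau)\rangle\le\lambda .
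\end{equation}
Since $w_i(P)\ge1$, we have $c_i(\tau)\le1$. As $1+y\ge2^y$ on $[0,1]$, it follows that
\begin{equation}\label{eq:exp}
 w_i(Q)\ge w_i(P)\,2^{\lambda c_i(\tau)} .
\end{equation}
By~\eqref{eq:step}, every node has $\|w(P)\|_1\le2^K+\lambda L\le2^{K+1}$. So every subdivided arc has price at most $1/2$ at every node.

The algorithm applies Theorem~\ref{thm:search} for $L=m,m^2,\dots$, up to $8m2^K$. It stops as soon as an output leaf $Q$ has $v(Q)=t$. The steps from the root to $Q$ form an $s$--$t$ walk. We return an $s$--$t$ path $R$ of $D$ contained in this walk, together with $w'=w(Q)$. By~\eqref{eq:exp}, $w_i'\ge w_i2^{\lambda c_i(R)}$, and by~\eqref{eq:step}, $\|w'\|_1\le\|w\|_1+\lambda L$.

\paragraph{The potential.}
If $v(P)$ lies on $R^*$, let $\phi(P)=\langle w(P),c(R^*[v(P),t])\rangle$ be the price of the rest of $R^*$. Define
\[
 \psi(P)=\begin{cases}
 -\infty&\text{if }v(P)=t,\\
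 (\phi(P)+|P|/4)/\lambda&\text{if }v(P)\text{ lies on }R^*\text{ and }v(P)\ne t,\\
 +\infty&\text{otherwise.}
 \end{cases}
\]
Where $\psi$ is infinite, (P2) is trivial and the empty step gives (P1). So suppose $\psi(P)$ is finite. We use that every subpath of $R^*$ costs at most $1$ in every criterion.

For (P1), let $v'$ be the last vertex of $R^*$ for which $R^*[v(P),v']$ has price at most $1$. Then $P$ has a child $Q$ with $v(Q)=v'$. If $v'=t$, we are done. Otherwise that subpath has price more than $1/2$. By~\eqref{eq:step}, $\phi(Q)\le\phi(P)-1/2+\lambda\le\phi(P)-1/4$, so $\psi(Q)\le\psi(P)$.

For (P2), let $Q$ have the same label as $P$, and let $X$ be their lowest common ancestor. Since $w(P)\ge w(X)$ and $w(Q)\ge w(X)$,
\[
 \phi(Q)-\phi(P)\le\langle w(Q)-w(X),\,c(R^*[v(P),t])\rangle\le\|w(Q)-w(X)\|_1\le\lambda\,d(P,Q).
\]

\paragraph{Reaching the target.}
Let $\Pi=\langle w,c(R^*)\rangle\le2^K$. Let $L$ be the first of $m,m^2,\dots$ that exceeds $8\Pi$. Then $L\le m\max\{1,8\Pi\}\le8m2^K$. For this $L$, Theorem~\ref{thm:search} gives an output leaf $Q$ with
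\[
 \lambda\psi(Q)\le\Pi+\lambda Km^2L=\Pi+L/8<L/4 .
\]
Every leaf whose vertex is not $t$ has $\lambda\psi\ge L/4$. Hence $v(Q)=t$, and the algorithm stops at this value of $L$ or earlier. Finally, $\lambda L\le8\lambda m(\Pi+1)\le(\Pi+1)/K$.

The number of labels and the depth are polynomial in the input size and $2^K$. Each step increases the bit length of the weights by a polynomial amount that does not depend on $w$. So the running time is as claimed.
\end{proof}

\begin{corollary}\label{cor:path}
The problem of finding a directed $s$--$t$ path $R$ that minimizes $\cost(R)$ has a deterministic polynomial-time $O(\ratio)$-approximation algorithm.
\end{corollary}

\begin{proof}
A shortest path under $\bar c$ determines $\OPT$ within a factor of $\ell$, and is optimal if $\OPT=0$. So by trying $O(\log\ell)$ values, we may assume that we know $B\in[\OPT,2\OPT]$. Delete the arcs with a cost above $B$ and divide all costs by $B$. Apply Theorem~\ref{thm:path} with all $w_i=1$ and $K=\lceil\log\ell\rceil+1$. Then $2^{\lambda c_i(R)}\le\|w'\|_1\le2\ell$, so $c_i(R)\le\log(2\ell)/\lambda=O(\ratio)$.
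\end{proof}

\section{A Nearly Tight Approximation Guarantee for MC-SNDP}

We now combine the three preceding sections, and then compare the result with the known lower bound.

\subsection{The Approximation Algorithm}

\begin{theorem}\label{thm:main}
Let $G=(V,E)$ be an undirected multigraph with $\ell$ nonnegative cost functions. Let $f$ be a skew-supermodular function that has a polynomial-time cut oracle and is covered by $E$. A deterministic polynomial-time algorithm finds a cover $F$ of $f$ with
\[
 \cost(F)\le O(\ratio)\cdot\OPT,
\]
where $\OPT$ is the minimum cost of a cover. In particular, this holds for MC-SNDP.
\end{theorem}

\begin{proof}
Jain's algorithm with costs $\bar c$ finds a cover $F_0$ with $\OPT\le\bar c(F_0)\le2\ell\,\OPT$. If $\bar c(F_0)=0$, we return $F_0$. Otherwise, one of the $O(\log\ell)$ values $B=\bar c(F_0)/2^j$, $0\le j\le\lceil\log(2\ell)\rceil$, lies in $[\OPT,2\OPT]$. For each value, we delete the edges with a cost above $B$, divide all costs by $B$, and run the algorithm below. A run is discarded if an LP is infeasible, a path is not found, or $\|w\|_1$ exceeds $2^K$. We return the best cover found. For the correct $B$ the instance is normalized, and we analyze that run.

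\paragraph{Description of the algorithm.}
Let $\Lambda=\lceil\log(12\ell^3)\rceil$ and $K=4\Lambda$, and define $\lambda$ by~\eqref{eq:param}. Set $w_i=12\ell^2$ for all $i$. Let $H$ be the set given by the first part of Theorem~\ref{thm:rounding}. For $p=6\ell^2,\dots,1$, if $H$ has deficiency $p$, do the following.
\begin{enumerate}
\item Add to $H$ the set given by the second part of Theorem~\ref{thm:rounding}.
\item While $H$ has deficiency $p$, construct the graph $D$ of Theorem~\ref{thm:reduction} and apply Theorem~\ref{thm:path} to $D$ and $w$. Add the edges of the resulting path to $H$, and replace $w$ by $w'$.
\end{enumerate}
At the end, $H$ covers $f$.

\paragraph{Analysis of the approximation ratio.}
Associate with each path the deficiency $p$ and the number of cores $\nu$ just before it is added. By Theorem~\ref{thm:rounding}, $p\le6\ell^2$ and $\nu\le2\ell$. By the first property in Theorem~\ref{thm:reduction}, each pair $(p,\nu)$ occurs at most once.

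Let $W=\|w\|_1$. Weights never decrease, so $W\ge12\ell^3\ge p\nu$. Provided $W\le2^K$, Theorem~\ref{thm:path} applies with the path $R^*$ of Theorem~\ref{thm:reduction}, and
\[
 \|w'\|_1\le W+\frac1K\Bigl(\frac{4W}{p\nu}+1\Bigr)\le W\Bigl(1+\frac5{Kp\nu}\Bigr).
\]
We have $\log(1+5y)\le8y$ for $y\ge0$, and $\sum_{j=1}^{q}1/j\le\log(2q)$. By induction over the paths, at all times
\[
 \log W\le\Lambda+\frac8K\sum_{p=1}^{6\ell^2}\frac1p\,\sum_{\nu=1}^{2\ell}\frac1\nu\le\Lambda+\frac{8\Lambda^2}{K}=3\Lambda\le K .
\]
So the proviso always holds, and the run is not discarded.

Let $y_i$ be the total $c_i$-cost of all the paths. The final weights satisfy $2^{\lambda y_i}\le w_i\le2^K$, so $y_i\le K/\lambda$. Adding the edges bought by rounding gives
\[
 \cost(H)\le12+\sum_{p=1}^{6\ell^2}\frac8p+\frac K\lambda\le12+8\Lambda+8K^2m^2=O(\ratio).
\]
Undoing the scaling multiplies this by $B\le2\OPT$.

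\paragraph{Running time.}
A run makes $O(\ell^2)$ calls to \textsc{Round} and computes $O(\ell^3)$ paths. Since $2^K\le(24\ell^3)^4$, each path takes polynomial time. The weights undergo polynomially many steps in total, so their bit length remains polynomial.
\end{proof}

\subsection{Hardness of Approximation}

The following is a direct consequence of the work of Carlson, Makarychev, and Mosenzon.

\begin{theorem}[\cite{CMM26}]\label{thm:hard}
Unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$, no deterministic polynomial-time algorithm approximates MC-SNDP within $o(\log^2\ell/(\log\log\ell)^4)$. This holds even if the only nonzero requirement is $r(s,t)=1$.
\end{theorem}

\begin{proof}
Under this assumption, it is shown in~\cite{CMM26} that the multi-criteria $s$--$t$ path problem has no deterministic polynomial-time approximation within $\varepsilon\log^2M/(\log\log M)^4$. Here $M$ is the size of the instance, $\varepsilon>0$ is a constant, and the graphs are two-terminal series-parallel digraphs. By induction over the series and parallel compositions, every undirected simple $s$--$t$ path in such a graph is also a directed path. So forgetting the orientations and setting $r(s,t)=1$ gives an equivalent MC-SNDP instance, and $\ell\le M$.
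\end{proof}

\section{Element and Vertex Connectivity}

In the \emph{element-connectivity} version of MC-SNDP, requirements are given only between terminals. The elements are the edges and the non-terminal vertices. Each pair $u,v$ must remain connected after the deletion of any set of fewer than $r(u,v)$ elements. In the \emph{vertex-connectivity} version, each pair must be joined by $r(u,v)$ internally vertex-disjoint paths.

\begin{theorem}\label{thm:vertex}
The element-connectivity version has a deterministic polynomial-time algorithm with approximation ratio $O(\ratio)$. The vertex-connectivity version with requirements at most $k$ has a randomized polynomial-time algorithm that, with high probability, achieves ratio $O(k^3\log n\,\ratio)$.
\end{theorem}

\begin{proof}
For element connectivity we use a known reduction to hypergraphs; see~\cite{CR16}. Replace each non-terminal $v$ by one copy $v_e$ for every incident edge $e$, and attach $e$ to $v_e$. Add a hyperedge consisting of all copies of $v$, and let $\mathcal H$ be the set of these hyperedges. Deleting the hyperedge of $v$ has the same effect on the connectivity of terminals as deleting $v$. Hence an edge set is feasible exactly when it covers
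\[
 f(S)=\max\{r(u,v):u\in S,\ v\notin S\}-|\delta_{\mathcal H}(S)| ,
\]
where $\delta_{\mathcal H}(S)$ is the set of hyperedges that meet both $S$ and its complement. This function is skew-supermodular. Its cut oracle requires one hypergraph minimum cut for each ordered pair, and each of these is a maximum-flow computation. So Theorem~\ref{thm:main} applies.

For vertex connectivity, Chuzhoy and Khanna~\cite{CK12} give a randomized polynomial-time construction of $O(k^3\log n)$ element-connectivity instances on $G$. The construction does not depend on the costs. Every solution of the vertex-connectivity instance is feasible for each of these instances. With high probability, every edge set that is feasible for all of them solves the vertex-connectivity instance. We approximate each instance and return the union.
\end{proof}

\section*{AI Disclosure}

This manuscript, including its proofs, was produced by an AI system. It has not been refereed.

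\begin{thebibliography}{GGP+94}\small

\bibitem[BLR25]{BLR25} \'E.~Bamas, S.~Li, and L.~Rohwedder. Randomized rounding over dynamic programs. arXiv:2511.03490, 2025.

\bibitem[BM04]{BM04} Y.~Bartal and M.~Mendel. Multi-embedding of metric spaces. \emph{SIAM J. Comput.}, 34(1), 2004.

\bibitem[CK12]{CK12} J.~Chuzhoy and S.~Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. \emph{Theory of Computing}, 8, 2012.

\bibitem[CMM26]{CMM26} C.~Carlson, Y.~Makarychev, and R.~Mosenzon. Hardness of approximation for shortest path with vector costs. In \emph{SODA}, 2026. arXiv:2510.21058.

\bibitem[CP05]{CP05} C.~Chekuri and M.~P\'al. A recursive greedy algorithm for walks in directed graphs. In \emph{FOCS}, 2005.

\bibitem[CR16]{CR16} C.~Chekuri and T.~Rukkanchanunt. A note on the survivable network design problem. arXiv:1608.02515, 2016.

\bibitem[CVZ10]{CVZ10} C.~Chekuri, J.~Vondr\'ak, and R.~Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. In \emph{FOCS}, 2010.

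\bibitem[GGP+94]{GGPSTW94} M.~Goemans, A.~Goldberg, S.~Plotkin, D.~Shmoys, \'E.~Tardos, and D.~Williamson. Improved approximation algorithms for network design problems. In \emph{SODA}, 1994.

\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[Jai01]{Jain01} K.~Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica}, 21(1), 2001.

\bibitem[KZ18]{KZ18} A.~Kasperski and P.~Zieli\'nski. Approximating the shortest path problem with scenarios. arXiv:1806.08936, 2018.

\bibitem[LSV22]{LSV22} A.~Laddha, M.~Singh, and S.~Vempala. Socially fair network design via iterative rounding. \emph{Oper. Res. Lett.}, 50(5), 2022.

\bibitem[LXZ24]{LXZ24} S.~Li, C.~Xu, and R.~Zhang. Polylogarithmic approximation for robust $s$-$t$ path. In \emph{ICALP}, 2024. arXiv:2305.16439.

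\bibitem[MOT24]{MOT24} Y.~Makarychev, M.~Ovsiankin, and E.~Tani. Approximation algorithms for $\ell_p$-shortest path and $\ell_p$-group Steiner tree. arXiv:2404.17669, 2024.

\bibitem[Nut10]{Nutov10} Z.~Nutov. Approximating Steiner networks with node-weights. \emph{SIAM J. Comput.}, 39(7), 2010.

\bibitem[Par19]{Parys19} P.~Parys. Parity games: Zielonka's algorithm in quasi-polynomial time. In \emph{MFCS}, 2019.

\bibitem[PST95]{PST95} S.~Plotkin, D.~Shmoys, and \'E.~Tardos. Fast approximation algorithms for fractional packing and covering problems. \emph{Math. Oper. Res.}, 20(2), 1995.

\bibitem[Sey95]{Seymour95} P.~Seymour. Packing directed circuits fractionally. \emph{Combinatorica}, 15(2), 1995.

\bibitem[TV26]{TV26} M.~Taziki and A.~Vakilian. Approximation algorithms for multi-criteria network design problems. arXiv:2611.04742, 2026.

\bibitem[WGMV95]{WGMV95} D.~Williamson, M.~Goemans, M.~Mihail, and V.~Vazirani. A primal-dual approximation algorithm for generalized Steiner network problems. \emph{Combinatorica}, 15(3), 1995.

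\end{thebibliography}

\end{document}
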